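\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Isospectral deformations of planar Neumann domains]
{Isospectral deformations of planar Neumann domains by scaled resonators at a single boundary point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any continuous path of bounded planar domains can be made isospectral for the Neumann Laplacian by changing the domains in an arbitrarily small neighbourhood of one boundary point. In particular, there are non-trivial continuous isospectral deformations of simply connected planar domains whose boundaries are rectifiable and smooth except at one point. The common spectrum is discrete and simple. The deformation is first designed with appendages of zero size, which exchange their eigenvalues with those of the domain, and is then lifted to thin rooms and passages.
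\end{abstract}

\maketitle

\section{Introduction}

Kac's question whether a planar domain is determined by its eigenvalues \cite{K} was answered in the negative by Gordon, Webb and Wolpert \cite{GWW}, for both Dirichlet and Neumann conditions. Many further examples have been assembled from copies of a single tile, see \cite{BCDS} and the review \cite{GT}. They come in finite collections, and varying the tile changes the spectrum. A different question is whether a domain can be \emph{deformed continuously} while all its eigenvalues stay fixed. Closed manifolds with this property have been known since the work of Gordon and Wilson \cite{GW}. For smooth planar domains the evidence points the other way. Dirichlet isospectral sets are compact \cite{OPS} and are expected to be discrete \cite{S}, and there are rigidity theorems for ellipses and for symmetric domains close to a disc \cite{HZ1,DKW,HZ2}; a survey is given in \cite{Z}. To our knowledge, no non-trivial isospectral deformation of a bounded connected planar domain has been found, for either boundary condition and with any regularity of the boundary.

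On the other hand, the Neumann spectrum reacts strongly to small changes of the domain. A tiny room attached by a thin passage creates an eigenvalue at any chosen place, a fact which goes back to Courant and Hilbert and was analysed in \cite{AHH}. Colin de Verdi\`ere used thin domains to prescribe finitely many Neumann eigenvalues \cite{CdV1}, and Hempel, Seco and Simon used infinitely many rooms to prescribe the essential spectrum \cite{HSS}; see also \cite{HKP}. The multiplicities which individual eigenvalues of Euclidean domains can have were studied recently in \cite{CLZ1,CLZ2}. These results do not give exact control of a whole discrete spectrum along a family.

The aim of this paper is to construct isospectral deformations for the Neumann condition, and to show that they can follow any given path. Let $\Omega_t$ be a continuous path of bounded domains sharing a short straight piece of boundary. We alter each $\Omega_t$ only inside a prescribed small disc centred on that piece, continuously in $t$, so that all the new domains have the same discrete spectrum (Theorem~\ref{thm:main}). If the $\Omega_t$ are smooth, the new domains are smooth except at one point. It follows that, in this class, the Neumann spectrum determines neither the area nor the number of holes.

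The strategy resembles that used in the approximation of quantum graph vertex couplings. Exner and Post \cite{EP}, building on \cite{CET}, realise a desired coupling by inserting short auxiliary edges with tuned parameters near the vertex, and then lifting this model to thin Neumann tubes. In our situation the vertex is a boundary point. The auxiliary edges end in small masses, so that the coupling depends on the energy, as it does for the corrugated boundaries of \cite{CK}. We call the lifted appendages \emph{resonators}. They are used in three steps:
\begin{enumerate}
\item Resonators of high frequency make a given number of eigenvalues simple and allow each of them to be shifted slightly. This provides transversality in the sense of \cite{CdV2}.
\item Further resonators fill a fine grid of energies. Whenever an eigenvalue of the domain has to advance, it changes places with the resonator at the next grid point, along a path on which the total spectrum is constant.
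\item The procedure is repeated at higher energies and closer to the chosen point, without changing the eigenvalues already fixed.
\end{enumerate}
The second step is the main new ingredient.

The result has clear limits. It does not cover Dirichlet conditions, and it does not decide the question for smooth or Lipschitz domains. Since Weyl's law holds in these cases, the theorem as stated cannot extend to them.

The next section explains the mechanism on a model. In Section~\ref{sec:res} we define the resonators and study their shrinking limit. Section~\ref{sec:iso} contains the three steps and the main theorem, and Section~\ref{sec:ex} gives examples.

\section{The exchange on the model level}

This section is motivation only, and none of it is used in the proofs. Attach to a boundary point $\xi$ an edge of negligible mass and stiffness $m\nu$, carrying a mass $m$ at its other end. If the domain vibrates at energy $\lambda$ with profile $f$, the mass has amplitude $(1-\lambda/\nu)^{-1}f(\xi)$. The appendage therefore acts as a $\delta$ coupling of strength $-m\lambda(1-\lambda/\nu)^{-1}$. Away from resonance it shifts different eigenvalues by amounts which are linearly independent functions of $\nu$. This underlies step~(1).

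Near a simple eigenvalue $\sigma$ with normalised eigenfunction $f$, the system is described to leading order by the matrix
\[
\begin{pmatrix}\sigma&c\\ c&\nu\end{pmatrix},\qquad c=-\nu\sqrt m\,f(\xi).
\]
Its eigenvalues equal two given numbers $b<b^+$ along the whole path
\[
\sigma=b\cos^2\theta+b^+\sin^2\theta,\qquad \nu=b+b^+-\sigma,\qquad |c|=(b^+-b)\sin\theta\cos\theta ,
\]
where $0\le\theta\le\pi/2$. At both ends the mass vanishes, and in between $\sigma$ and $\nu$ have changed places. The mass required is of order $(b^+-b)^2$. Thus $\sigma$ can travel a finite distance in many short steps, using only arbitrarily small appendages.

\section{Resonators on planar domains}\label{sec:res}

All functions are real-valued, and $\|\cdot\|_X$ denotes the norm of $L^2(X)$. The Neumann Laplacian of a domain $X$ is the operator associated with the form $\|\nabla u\|_X^2$ on $H^1(X)$.

\subsection{The domains and their parameters}\label{sec:dom}

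Let $U\subset\R^2$ be the open disc of radius $r\le1/2$ about the origin, and put $D=U\cap\{x_2<0\}$. Let $T$ be a finite disjoint union of compact intervals. A \emph{path of domains} is a family $(\Omega_t)_{t\in T}$ which on each component of $T$ has the form $\Omega_t=\Phi_t(\Omega)$, where
\begin{itemize}
\item $\Omega$ is a bounded connected Lipschitz domain with $\Omega\cap U=D$;
\item the $\Phi_t$ are $C^1$ embeddings into $\R^2$ of a closed disc containing $\Omega\cup U$, equal to the identity on $U$ and continuous in $t$ in the $C^1$ norm.
\end{itemize}
We fix such a path, and we identify $\xi\in\R$ with the point $(\xi,0)$.

A resonator has four parameters: a \emph{position} $\xi$, a \emph{size} $\eps\ge0$, and numbers $\alpha,\beta>0$, with $4\eps^2<\min\{1,\alpha,\beta\}$. Its \emph{frequency} is $\nu=1/(\alpha\beta)$ and its \emph{base} is $[\xi-\eps,\xi+\eps]$. For $\eps>0$ put $w=\eps^3$ and attach to $D$ the polygon
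\[
\bigl((\xi-w,\xi+w)\times[0,\beta\eps]\bigr)\cup\bigl((\xi-\eps,\xi+\eps)\times(\beta\eps,(\alpha+\beta)\eps)\bigr).
\]
Round each of the eight corners by a scaled copy of one fixed convex arc, which joins the two sides smoothly at distance $w$ from the corner. The attached set is denoted by $R$. It consists of the \emph{passage} $P=R\cap\{w<x_2<\beta\eps-w\}$, a rectangle of height $\ell=\beta\eps-2w$, the \emph{foot} $F$ below $P$, and the \emph{room} $B$ above $P$. We have $|B|=2\alpha\eps^2+O(w^2)$. The rectangular part $B\cap\{\beta\eps+w<x_2<(\alpha+\beta)\eps-w\}$ of the room is denoted by $B'$. For $\eps=0$ nothing is attached, and we call the resonator a \emph{ghost}.

A \emph{configuration} $z$ is a finite list of resonators whose bases are disjoint subsets of $(-r/2,r/2)$ and whose closures lie in $U$. It is \emph{proper} if it has no ghosts. Let $\Omega_t(z)$ be $\Omega_t$ with these resonators attached. We define $H(t,z)$ as the direct sum of the Neumann Laplacian of $\Omega_t(z)$ and the diagonal matrix of the frequencies of the ghosts. Its vectors are written $(f,v)$ and its eigenvalues
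\[
0=\lambda_0<\lambda_1(t,z)\le\lambda_2(t,z)\le\cdots .
\]
The \emph{free parameters} at $z$ are all four parameters of each resonator of positive size, and the parameter $\beta$ of each ghost.

We use two standard facts. The first is unique continuation. By even reflection, a Neumann eigenfunction is real-analytic up to any free piece of the straight boundary. It cannot vanish on an interval there, since its Cauchy data would vanish. Hence \emph{a product of two eigenfunctions does not vanish identically on such an interval}. Reflection also shows that $L^2$ convergence of eigenfunctions with bounded eigenvalues implies locally uniform convergence on the interval.

The second is perturbation theory \cite[Ch.~VII]{Ka}. Fix $t$ and let $z$ be proper. The nearby domains are images of $\Omega_t(z)$ under diffeomorphisms depending smoothly on the parameters. Suppose an eigenvalue $\lambda$ has the orthonormal eigenbasis $u_1,\dots,u_k$. Then the $k$ eigenvalues issuing from it are those of a smooth symmetric matrix function $M$, with $M(z)=\lambda\,\mathrm{Id}$ and $\partial_sM_{ij}(z)=d_s(u_i,u_j)$ for each parameter $s$. Here $d_s$ is given by Hadamard's formula
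\begin{equation}\label{eq:had}
d_s(u,u')=\int\bigl[(\nabla u\cdot\nabla u'-\lambda uu')\operatorname{div}V-\nabla u\cdot(DV+DV^{\mathsf T})\nabla u'\bigr],
\end{equation}
where $V$ is any Lipschitz field, supported near the resonator, which generates the change of $s$. Stretching $B'$ or $P$ vertically gives
\begin{equation}\label{eq:ab}
d_\alpha(u,u')=\frac{\eps}{\alpha\eps-2w}\int_{B'}e(u,u'),\qquad d_\beta(u,u')=\frac\eps\ell\int_Pe(u,u'),
\end{equation}
where $e(u,u')=\partial_1u\,\partial_1u'-\partial_2u\,\partial_2u'-\lambda uu'$.

\subsection{The shrinking limit}

Consider one resonator with $\eps>0$, and put $L=\log(1/\eps)$. Let $G$ be the union of $F$ and the lower half-disc of radius $4w$ about $\xi$. For $u\in H^1(\Omega_t(z))$ we denote by $\hat u$, $u_-$, $u_+$ and $u_B$ the means of $u$ over the semicircle bounding that half-disc, the bottom of $P$, the top of $P$, and $B$. Then
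\begin{gather}
|\hat u|\le CL^{1/2}\|u\|_{H^1(D)},\qquad |u_--\hat u|+w^{-1}\|u-u_-\|_G\le C\|\nabla u\|_G,\label{eq:foot}\\
\eps^{-1}\|u-u_B\|_B+L^{-1/2}|u_+-u_B|\le C\|\nabla u\|_B,\label{eq:room}\\
(2w/\ell)\,|u_+-u_-|^2\le\|\partial_2u\|_P^2,\qquad \|u-u_-\|_P\le C\eps\|\nabla u\|_P .\label{eq:pass}
\end{gather}
The constant depends only on $r$, on two-sided bounds for $\alpha$ and on an upper bound for $\beta$. Indeed, $G$ has a fixed shape, so the second estimate in \eqref{eq:foot} follows from the trace and Poincar\'e inequalities by scaling. The same holds at the upper end of the passage, and the main part of the room is convex with bounded aspect ratio. The factors $L^{1/2}$ come from integrating the radial derivative of semicircular means. Finally, \eqref{eq:pass} follows by integration along and across $P$. Combining the estimates gives
\begin{equation}\label{eq:tail}
\|u\|_R^2\le C(\beta+\eps)\|\nabla u\|_R^2+C\eps\|u\|_{H^1(D)}^2 .
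\end{equation}

The following convergence result is of a classical type \cite{AHH}. We prove it in the form needed.

\begin{proposition}\label{prp:conv}
Let $(t^i,z^i)\to(t,z)$. Then $\lambda_j(t^i,z^i)\to\lambda_j(t,z)$ for every $j$. Any sequence $u^i$ of normalised eigenvectors with bounded eigenvalues has a subsequence converging to a normalised eigenvector $(f,v)$ of $H(t,z)$, in the following sense. Outside the resonators which become ghosts, $u^i\to f$ in $H^1$. On the $l$-th such resonator, if it has positive size,
\begin{equation}\label{eq:conv}
|B|^{1/2}u^i_B\to v_l,\qquad \|\partial_2u^i\|_P^2\to\nu_lv_l^2,\qquad \|\partial_1u^i\|_P+\|\nabla u^i\|_{F\cup B}+\|u^i\|_P\to0 .
\end{equation}
\end{proposition}

Here the domains without the shrinking resonators are identified with $\Omega_t(z)$ by diffeomorphisms which tend to the identity in $C^1$ and equal the identity near the ghosts of $z$.

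\begin{proof}
Passing to a subsequence, we may discard the entries which are ghosts for all $i$, since they are convergent direct summands. We may assume that the other entries have positive size.

Let $(f,v)$ lie in the span of the first $j+1$ eigenvectors of $H(t,z)$. Near each ghost $f$ is smooth. We make it constant within distance $4w$ of $\xi$, changing it by $O(w)$ in $H^1$. We extend it by this constant to $F$, by $v_l|B|^{-1/2}$ to $B$, and linearly in $x_2$ to $P$. The squared norm on $R$ tends to $v_l^2$. The energy on $R$ tends to $\nu_lv_l^2$, because $2w/(\ell|B|)\to\nu_l$. The min-max principle gives $\limsup\lambda_j(t^i,z^i)\le\lambda_j(t,z)$.

Conversely, let $u^i$ be bounded in $H^1$. Along a subsequence $u^i\to f$ weakly in $H^1$ and strongly in $L^2$ on $\Omega_t(z)$, and $|B|^{1/2}u_B^i\to v_l$. By \eqref{eq:foot}--\eqref{eq:pass} we have
\[
\|u^i\|_{F\cup P}+\|u^i-u^i_B\|_B\to0,\qquad \liminf\|\partial_2u^i\|_P^2\ge\nu_lv_l^2 .
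\]
So scalar products pass to the limit and the energy is lower semicontinuous. Apply this to orthonormal eigenfunctions with indices $0,\dots,j$. The limits are orthonormal, and the $k$-th has energy at most $\lambda_k(t,z)$. By induction on $k$, it is an eigenvector with exactly this eigenvalue. Hence the eigenvalues converge and no energy is lost in the limit, which gives the remaining assertions.
\end{proof}

\begin{corollary}\label{cor:c1}
If $\lambda_j(t,z)$ is simple and the parameter $s$ is free at $z$, then $\partial_s\lambda_j$ exists and is continuous in a neighbourhood of $(t,z)$.
\end{corollary}

\begin{proof}
For a resonator of positive size, use \eqref{eq:had} with a smooth field $V$ and the $H^1$ convergence. For a ghost, \eqref{eq:ab} and \eqref{eq:conv} give $\partial_{\beta_l}\lambda_j\to-\nu_lv_l^2/\beta_l$. This is the derivative at the limit point.
\end{proof}

\subsection{The coupling at the foot}

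Next we recover the amplitude of the mass in the model.

\begin{lemma}\label{lem:amp}
In the situation of Proposition~\ref{prp:conv}, let $u^i\to(f,v)$ be eigenfunctions with eigenvalues $\lambda^i\to\lambda$. Consider a resonator with sizes $0<\eps^i\to0$, positions $\xi^i\to\xi$ and frequencies $\nu^i\to\nu$. Then
\begin{equation}\label{eq:amp}
(1-\lambda^i/\nu^i)\,u_B^i\to f(\xi).
\end{equation}
If $\lambda\ne\nu$, and $u'^i\to(f',v')$ is a second sequence with the same eigenvalues, then
\begin{equation}\label{eq:dalpha}
(\eps^i)^{-2}d_\alpha(u^i,u'^i)\to-\frac{2\lambda f(\xi)f'(\xi)}{(1-\lambda/\nu)^2}.
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $i$. Let $s\in[0,\ell]$ be the height in $P$, let $\bar u(s)$ be the cross-sectional mean, and put $u^\perp=u-\bar u$. Then $\bar u''=-\lambda\bar u$, and integrating the equation over $B$ gives $2w\bar u'(\ell)=\lambda|B|u_B$. Both $u_B$ and $\sup|\bar u|$ are $O(\eps^{-1})$, and $\ell|B|/(2w)=\nu^{-1}(1+O(\eps^2))$. Taylor's formula yields
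\begin{equation}\label{eq:taylor}
u_-=u_+-(\lambda/\nu)u_B+O(\eps).
\end{equation}

Test the eigenvalue equation with the function which equals $u-u_B$ on $B$, equals $(s/\ell)(u^\perp+u_+-u_B)$ on $P$, and vanishes elsewhere. This gives
\begin{multline*}
\|\nabla u\|_B^2-\lambda\|u-u_B\|_B^2+\lambda|B|u_B(u_+-u_B)\\
+\int_P\frac s\ell\bigl(|\nabla u^\perp|^2-\lambda|u^\perp|^2\bigr)+\frac1\ell\int_Pu^\perp\partial_2u^\perp=0 .
\end{multline*}
By the transverse Poincar\'e inequality, the first integral is non-negative for small $\eps$, and the last term is bounded by $C(w/\ell)\|\nabla u\|_P^2$. Using \eqref{eq:room} we get
\begin{equation}\label{eq:gradB}
\|\nabla u\|_B\le C\eps\|\nabla u\|_P+C\eps^2L^{1/2}|u_B| .
\end{equation}
In particular $|u_+-u_B|\le C\eps L\to0$.

It remains to identify the limit of $u_-$. Let $\chi$ be a fixed radial cut-off about $\xi$, equal to one near $\xi$, whose support avoids the other bases. Put $k=\Delta(\chi\log|x-\xi|)$ for $x\ne\xi$; this function is smooth and vanishes near $\xi$. Test the equation with the function $g$ which equals $\chi\log\max\{|x-\xi|,4w\}$ on $D$, equals $\log4w$ on $R$, and vanishes elsewhere. The result is
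\[
\pi\hat u=-\int_Du\,(k+\lambda g)-\lambda\log(4w)\int_Ru .
\]
The last term is $O(\eps L)$. The first tends to $-\int_Df\,(k+\lambda\chi\log|x-\xi|)$, which equals $\pi f(\xi)$ by Green's formula. Moreover, $\|\nabla u\|_G\to0$ by Proposition~\ref{prp:conv}, so \eqref{eq:foot} gives $u_-\to f(\xi)$. Now \eqref{eq:amp} follows from \eqref{eq:taylor}.

If $\lambda\neq\nu$, then $u_B$ is bounded by \eqref{eq:amp}, and $\|\nabla u\|_P\to0$ by \eqref{eq:conv}. Hence \eqref{eq:gradB} gives $\|\nabla u\|_B=o(\eps)$. The same holds for $u'$. By \eqref{eq:ab} and \eqref{eq:room}, $d_\alpha(u,u')=-2\eps^2\lambda u_Bu'_B+o(\eps^2)$, which proves \eqref{eq:dalpha}.
\end{proof}

\section{Isospectral paths}\label{sec:iso}

\subsection{Keeping finitely many eigenvalues fixed}

We call a point $p=(t,z)$ \emph{$n$-regular} if $\lambda_0<\lambda_1<\dots<\lambda_{n+1}$ and the differential of $(\lambda_1,\dots,\lambda_n)$ in the free parameters is onto $\R^n$. This is an open condition by Corollary~\ref{cor:c1}. An \emph{$n$-pinned path} is a continuous family $z(t)$, $t\in T$, of proper configurations such that every $(t,z(t))$ is $n$-regular and $\lambda_1,\dots,\lambda_n$ do not depend on $t$. We denote these constants by $a_1,\dots,a_n$. An open interval $I\subset(-r/2,r/2)$ is \emph{free} for a family if its closure meets none of the bases. Vectors are measured in the maximum norm.

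\begin{lemma}\label{lem:pin}
Let $\kappa\mapsto p(\kappa)$ be a continuous map from a compact metric space to the $n$-regular points. There are $\rho>0$ and linear maps $E(\kappa)$ from $\R^n$ to the space of resonator parameters, continuous in $\kappa$, with the following property. For $|\tilde p-p(\kappa)|\le\rho$ and $|y|\le\rho$, the system
\[
\lambda_j\bigl(\tilde p+E(\kappa)c\bigr)=\lambda_j(p(\kappa))+y_j,\qquad j=1,\dots,n,
\]
has a locally unique solution $c$. It is continuous in $(\kappa,\tilde p,y)$ and vanishes for $\tilde p=p(\kappa)$, $y=0$. The corrected point is $n$-regular and has the same ghosts as $\tilde p$. If $\tilde p$ is proper, then $c$ is smooth in $y$ and in the resonator parameters of $\tilde p$.
\end{lemma}

\begin{proof}
Near each $\kappa_0$, Corollary~\ref{cor:c1} gives a continuous right inverse of the differential which uses only parameters free at $p(\kappa_0)$. Glue finitely many of these by a partition of unity to get $E$. We can arrange that $E$ changes $\xi_l,\eps_l,\alpha_l$ only where $\eps_l$ is bounded away from zero. The derivative of the left-hand side in $c$ is then jointly continuous, and it equals the identity at $\tilde p=p(\kappa)$, $c=0$. The contraction principle applies on a small ball, uniformly in $\kappa$. Smoothness follows from the implicit function theorem.
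\end{proof}

\subsection{Control by resonators of high frequency}

\begin{lemma}\label{lem:ctrl}
Let $z(t)$ be a continuous family of proper configurations with a free interval $I$, and let $\Lambda,\gamma>0$. There are a list $z_0$ of ghosts in $I$, with $\alpha=1$ and frequencies above $\Lambda+1$, and a neighbourhood $\mathcal O$ of $\{(t,z(t),z_0):t\in T\}$, such that the following holds at every proper point of $\mathcal O$.

Let $\sigma_1,\dots,\sigma_k\in(0,\Lambda]$ be eigenvalues at mutual distance at least $\gamma$, and let $u_j,u_j'$ be non-zero eigenfunctions for $\sigma_j$. Then the $k$ vectors $\bigl(d_{\alpha_l}(u_j,u_j')\bigr)_l$, indexed by the new resonators $l$, are linearly independent.
\end{lemma}

\begin{proof}
Consider all data consisting of $t$, such eigenvalues $\sigma_j$ of $\Omega_t(z(t))$, and normalised eigenfunctions $f_j,f_j'$. They form a compact set by Proposition~\ref{prp:conv}. For each datum the functions
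\[
(\xi,\nu)\mapsto\sigma_jf_j(\xi)f_j'(\xi)(1-\sigma_j/\nu)^{-2}
\]
are linearly independent on $I\times(\Lambda+1,\infty)$. Indeed, their poles in $\nu$ are distinct, and $f_jf_j'$ does not vanish identically on $I$. By compactness there is one finite set of points $(\xi_l,\nu_l)$ on which they are independent for all data. We may move the $\xi_l$ slightly to make them distinct. These points define $z_0$.

If no neighbourhood had the stated property, there would be a sequence of proper points converging to some $(t,z(t),z_0)$ with dependent vectors. Normalise the eigenfunctions and divide the $l$-th components by $\eps_l^2$. The limit \eqref{eq:dalpha} then contradicts the choice of the points.
\end{proof}

We now carry out step (1). The codimension count in the proof is the usual non-crossing argument, cf.\ \cite{T}.

\begin{proposition}\label{prp:reg}
Let $z(t)$ be an $n$-pinned path with a free interval $I$, and let $N>n$. By an arbitrarily small change of $z(t)$ and the addition of arbitrarily small resonators in $I$, one obtains an $n$-pinned path with the same $a_1,\dots,a_n$, all of whose points are $N$-regular. The new resonators have $\alpha$ close to $1$ and frequencies above $\max_t\lambda_{N+1}$. The eigenvalues $\lambda_1,\dots,\lambda_{N+1}$ change arbitrarily little.
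\end{proposition}

\begin{proof}
We add two lists of resonators, in two separated subintervals of $I$.

First apply Lemma~\ref{lem:ctrl} with $\Lambda>\max_t\lambda_{N+1}$, and with $\gamma$ smaller than all gaps between $a_1,\dots,a_n$ and $\min_t\lambda_{n+1}$. Give the ghosts a small positive size, and let their parameters $\alpha=(\alpha_l)$ range over a small open cube $A$ about $(1,\dots,1)$. Restore $a_1,\dots,a_n$ by Lemma~\ref{lem:pin}. This gives points $p(t,\alpha)\in\mathcal O$. Call $(t,\alpha)$ \emph{good} if $\lambda_1<\dots<\lambda_{N+1}$ at $p(t,\alpha)$. The good set is open in $T\times A$.

Fix $t$, and suppose that at some $\alpha$ an eigenvalue $\lambda_j$ with $n<j\le N$ has multiplicity $k\ge2$. Let $M$ be its matrix function from Section~\ref{sec:dom}. The nearby points at which these $k$ eigenvalues coincide satisfy $M_{12}=M_{11}-M_{22}=0$. Every non-trivial linear combination of $\mathrm dM_{12}$ and $\mathrm d(M_{11}-M_{22})$ is a non-zero multiple of $d(u,u')$, where $u,u'$ arise from the first two basis vectors by a rotation. By Lemma~\ref{lem:ctrl}, these two differentials and $\mathrm d\lambda_1,\dots,\mathrm d\lambda_n$ are independent in the variables $(c,\alpha)$, where $c$ is the correction of Lemma~\ref{lem:pin}.

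On the manifold $\{\lambda_1=a_1,\dots,\lambda_n=a_n\}$, which has coordinates $\alpha$, the two equations therefore define a submanifold of codimension two. Sorting the bad points by the indices of the coinciding eigenvalues, we cover them by countably many such submanifolds. Hence the good $\alpha$ form a non-empty path-connected set: two of them can be joined by segments through a generic third.

By compactness we can divide $T$ into finitely many intervals, on each of which a constant $\alpha$ is good. At a division point, join the two constants by a good path. This path remains good for nearby $t$, so it can be traversed in a short time. We obtain an $n$-pinned path along which $\lambda_1<\dots<\lambda_{N+1}$.

Apply Lemma~\ref{lem:ctrl} to this path, with $\gamma$ smaller than all these gaps. Give the new ghosts a small positive size and restore $a_1,\dots,a_n$ again. The lemma, with $u_j=u_j'$, says that $\mathrm d\lambda_1,\dots,\mathrm d\lambda_N$ are now independent.
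\end{proof}

\subsection{The exchange of two eigenvalues}\label{sec:exch}

Consider a path as produced by Proposition~\ref{prp:reg}. Write $\mu_j(t)$ for its eigenvalues, and suppose that $\mu_{N+1}(t)>\Lambda$ on $T$. By Lemma~\ref{lem:pin} there are proper configurations $z(t,y)$, $y\in\R^N$, $|y|\le\rho$, continuous in $(t,y)$ and smooth in $y$, with
\begin{equation}\label{eq:tune}
\lambda_j(t,z(t,y))=\mu_j(t)+y_j,\qquad j=1,\dots,N .
\end{equation}
Let $I$ be free for this family. We decrease $\rho$ so that, for all $t$ and $y$, the numbers $0,\mu_1(t),\dots,\mu_N(t),\lambda_{N+1}(t,z(t,y))$ are more than $4\rho$ apart, and the last one exceeds $\Lambda$.

\begin{lemma}\label{lem:swap}
Fix $t\in T$, an index $n<j\le N$ and $\eta>0$. There are $h>0$ and a null set $\mathcal N\subset\R^{N-n+1}$ with the following property. Suppose
\[
b=(b_{n+1},\dots,b_j,b_j^+,b_{j+1},\dots,b_N)\notin\mathcal N,\qquad |b_i-\mu_i(t)|\le\rho/2,\qquad 0<b_j^+-b_j<h .
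\]
Then there is a continuous path of configurations, each consisting of some $z(t,y)$ and one further resonator $(\xi,\eps,1,1/\nu)$ with base in $I$, with $\xi$ fixed, $\eps<\eta$ and $|\nu-\mu_j(t)|\le\rho$, such that:
\begin{enumerate}
\item all its points are $(N+1)$-regular, with $(\lambda_1,\dots,\lambda_{N+1})=(a_1,\dots,a_n,b)$ and $\lambda_{N+2}>\Lambda$;
\item $\eps=0$ at both ends, with $\nu=b_j^+$ at one end and $\nu=b_j$ at the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Use $\sigma_i=\mu_i(t)+y_i$, $n<i\le N$, as coordinates. By compactness it suffices to treat vectors $b$ close to $b^\circ=(\sigma^\circ_{n+1},\dots,\sigma_j^\circ,\sigma_j^\circ,\dots,\sigma_N^\circ)$, for a given $\sigma^\circ$ with $|\sigma_i^\circ-\mu_i(t)|\le\rho/2$.

Choose $\xi\in I$ and $0<\delta\le\rho/4$ such that the $j$-th eigenfunction of $\Omega_t(z(t,y))$ is non-zero at $\xi$ whenever $y_1=\dots=y_n=0$ and $|\sigma-\sigma^\circ|\le2\delta$. Put
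\[
K=\{(\sigma,\nu):|\sigma-\sigma^\circ|\le2\delta,\ |\nu-\sigma_j^\circ|\le2\delta\}
\]
and attach the resonator $(\xi,\eps,1,1/\nu)$. By Corollary~\ref{cor:c1} and the implicit function theorem, for small $\eps$ we can choose $y_1,\dots,y_n$ as functions of $(\sigma,\nu,\eps)$ so that $\lambda_i=a_i$ for $i\le n$. These functions vanish at $\eps=0$. We obtain a continuous map
\[
\Psi=(\lambda_{n+1},\dots,\lambda_{N+1})\colon K\times[0,\eps_0]\to\R^{N-n+1}.
\]
At $\eps=0$ it is the increasing rearrangement of $(\sigma,\nu)$. Where the eigenvalues are simple, $\Psi$ is smooth for $\eps>0$, and its derivatives in $(\sigma,\nu)$ are continuous up to $\eps=0$.

We claim that $\lambda_j<\lambda_{j+1}$ on $K$ for all sufficiently small $\eps>0$. Otherwise there is a sequence $\eps\to0$ along which this eigenvalue is multiple. We can then choose normalised eigenfunctions with $u_B=0$. By Proposition~\ref{prp:conv}, a subsequence converges to $(f,0)$, where $f$ is a normalised $j$-th eigenfunction of one of the domains considered above. But \eqref{eq:amp} gives $f(\xi)=0$, contrary to the choice of $\xi$.

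Fix $\eps_0<\eta$ so small that the claim holds at $\eps_0$ and the base lies in $I$. We also require that $|\Psi-\Psi|_{\eps=0}|<\delta$ and $\lambda_{N+2}>\max\{\Lambda,\lambda_{N+1}\}$ throughout. Let $h>0$ be the minimum of $\lambda_{j+1}-\lambda_j$ on $K\times\{\eps_0\}$. Let $\mathcal N$ be the set of critical values of $\Psi$ on its smooth locus; it is null by Sard's theorem.

Suppose that $b\notin\mathcal N$, $|b-b^\circ|\le\delta$ and $0<b_j^+-b_j<h$. The compact set $\Psi^{-1}(b)$ misses $K\times\{\eps_0\}$ by the choice of $h$. It misses $\partial K\times[0,\eps_0]$, where $|\Psi-b^\circ|>\delta$. At $\eps=0$ it has exactly two points, given by $(\sigma_j,\nu)=(b_j,b_j^+)$ and $(\sigma_j,\nu)=(b_j^+,b_j)$. At these points the derivative of $\Psi$ in $(\sigma,\nu)$ is a permutation matrix, so near each of them $\Psi^{-1}(b)$ is a graph over $\eps\ge0$. Elsewhere it is a smooth curve.

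Thus $\Psi^{-1}(b)$ is a compact one-dimensional topological manifold with exactly two boundary points, and these are joined by an arc. Along the arc $\mathrm d\Psi$ is onto, and $\lambda_1,\dots,\lambda_n$ can be varied through $y_1,\dots,y_n$. Hence its points are $(N+1)$-regular.
\end{proof}

Step (2) consists of a finite sequence of such exchanges, followed by the lift of the ghosts to resonators of positive size.

\begin{proposition}\label{prp:step}
Let $z(t)$ be an $n$-pinned path with a free interval $I$, and let $\Lambda,\eta>0$. Then there is an $n'$-pinned path with $n'>n$, with the same $a_1,\dots,a_n$, and with $\lambda_{n'+1}>\Lambda$ on $T$.

It is obtained by changing the parameters of $z(t)$ by less than $\eta$ and adding resonators with bases in $I$. These have diameter less than $\eta$, satisfy $1/2<\alpha<2$, and have frequencies above $\frac12\min_t\lambda_{n+1}(t,z(t))$.
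\end{proposition}

\begin{proof}
We may assume $\Lambda>\max_t\lambda_{n+1}+1$. Choose $N>n$ with $\lambda_{N+1}>\Lambda$ on $T$, and apply Proposition~\ref{prp:reg} in a part of $I$. We are then in the situation of \eqref{eq:tune}, with a smaller free interval, again called $I$, and with $\rho$ as small as we wish.

\emph{The grid.} Subdivide each component of $T$ by points $t_0<t_1<\cdots$ so that every $\mu_j$, $j\le N$, varies by at most $\rho/8$ on each $[t_i,t_{i+1}]$. Apply Lemma~\ref{lem:swap}, with a small bound on the size, at all division points and for all $n<j\le N$. Let $h_0<\rho/8$ be smaller than all the resulting numbers $h$.

Choose a finite subset $\mathcal G$ of $[\min_t\mu_{n+1}-\rho,\ \max_t\mu_N+\rho]$ which meets every subinterval of length $h_0$. After a generic small displacement of a slightly finer such set, no increasing $(N-n+1)$-tuple from $\mathcal G$ lies in any of the finitely many null sets. Put $n'=n+\#\{g\in\mathcal G:g\le\Lambda\}$; then $n'>n$. For each $i$ and $n<j\le N$, choose $g_j^i\in\mathcal G$ within $h_0$ of $\mu_j(t_i)$.

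\emph{The path with ghosts.} Add $\#\mathcal G-(N-n)$ ghosts in $I$, all with $\alpha=1$. We describe a continuous path on each component of $T$.

While $t$ runs from $t_i$ to $t_{i+1}$, take $y_j=0$ for $j\le n$ and $y_j=g_j^i-\mu_j(t)$ for $j>n$. The eigenvalues of the domain with indices $n+1,\dots,N$ then stay at the points $g_j^i$. The frequencies of the ghosts occupy the remaining points of $\mathcal G$, one each.

At $t_{i+1}$ we keep $t$ fixed and move these eigenvalues from $g_j^i$ to $g_j^{i+1}$, one eigenvalue and one grid step at a time. The $j$-th eigenvalue stays within $\rho/4$ of $\mu_j(t_{i+1})$. So the grid point it must reach next is always occupied by a ghost. Slide the ghosts along $I$, preserving their order, until this one is at the position $\xi$ of Lemma~\ref{lem:swap} and the others are outside the largest base it will need. Sliding ghosts does not change the operator. Then follow the path of that lemma in the appropriate direction. At its end the eigenvalue and the ghost have changed places.

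Along the whole path, the spectrum in $(0,\Lambda]$ consists exactly of $a_1,\dots,a_n$ and the grid points $g\le\Lambda$, all simple. Every point of the path is $n'$-regular. This follows from \eqref{eq:tune}, from Lemma~\ref{lem:swap}(1), and from the fact that each idle ghost is controlled by its own $\beta$.

\emph{The lift.} Parametrise the path as $\tau\mapsto(t(\tau),z(\tau))$, $\tau\in T$, where $t(\cdot)$ is non-decreasing and maps each component onto itself. For small $\theta>0$, replace $t(\tau)$ by $(1-\theta)t(\tau)+\theta\tau$, and add $\theta$ to the size of each of the $\#\mathcal G-(N-n)$ new entries. By Lemma~\ref{lem:pin} with $y=0$, a correction tending uniformly to zero with $\theta$ restores the first $n'$ eigenvalues. The configurations are now proper, and the new time is a homeomorphism of $T$. Using it as the parameter, we obtain an $n'$-pinned path with $\lambda_{n'+1}>\Lambda$.

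The stated bounds hold if the changes in Proposition~\ref{prp:reg}, the sizes in Lemma~\ref{lem:swap}, and $\rho$ and $\theta$ are small enough.
\end{proof}

\subsection{Passage to the limit}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $(\Omega_t)_{t\in T}$ be a path of domains as in Section~\ref{sec:dom}, and let $\delta>0$. There are bounded connected domains $\wt\Omega_t\supset\Omega_t$ and a sequence $0=a_0<a_1<a_2<\cdots\to\infty$ with the following properties.
\begin{enumerate}
\item For every $t\in T$, the Neumann Laplacian of $\wt\Omega_t$ has compact resolvent, and its eigenvalues, counted with multiplicity, are $a_0,a_1,a_2,\dots$
\item $\wt\Omega_t$ coincides with $\Omega_t$ outside the disc of radius $\delta$ about the origin.
\item $\wt\Omega_t$ arises by attaching a sequence of disjoint resonators whose parameters are continuous in $t$ and which converge to the origin uniformly in $t$.
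\end{enumerate}
In particular, $\partial\wt\Omega_t$ depends continuously on $t$ in the Hausdorff distance. It has finite length and the same number of components as $\partial\Omega_t$. If $\partial\Omega_t$ is smooth, then $\partial\wt\Omega_t$ is smooth except at the origin.
\end{theorem}

\begin{proof}
Assume $\delta\le r/2$, and put $I_k=(3^{-k}\delta,\,2\cdot3^{-k}\delta)$. The empty configuration is a $0$-pinned path. Apply Proposition~\ref{prp:step} successively for $k=1,2,\dots$, with $I=I_k$, $\Lambda=k$ and $\eta=\eta_k$. This gives $n_k$-pinned paths with $n_k\to\infty$, and a strictly increasing sequence $a_j$.

The resonators added at stage $k$ have bases in $I_k$, lie within $3^{1-k}\delta$ of the origin, and satisfy $1/2<\alpha<2$. For $k\ge2$ they also satisfy $\beta<4/(k-1)$. These are open conditions, and $T$ is compact. We can therefore choose each $\eta_k$ so small, depending on the previous stages, that:
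\begin{itemize}
\item the parameters of every resonator converge uniformly on $T$;
\item the limits form proper configurations satisfying the same conditions;
\item the domain $\Omega_t^K$, formed by the resonators of the first $K$ stages with their limiting parameters, satisfies $|\lambda_j(\Omega_t^K)-a_j|\le1/K$ for $j\le n_K$.
\end{itemize}
The last requirement uses Proposition~\ref{prp:conv}. Put $\wt\Omega_t=\Omega_t^\infty=\bigcup_K\Omega_t^K$.

The bases are disjoint, so the sizes of all resonators added after stage $K$ have sum at most $3^{-K}$. This gives (2), (3) and the assertions about the boundary. Summing \eqref{eq:tail} over these resonators, we also get
\begin{equation}\label{eq:tight}
\|u\|^2_{\Omega_t^{K'}\setminus\Omega_t^K}\le\frac CK\,\|u\|^2_{H^1(\Omega_t^{K'})},\qquad 1\le K<K'\le\infty .
\end{equation}
The embedding $H^1(\Omega_t^K)\subset L^2(\Omega_t^K)$ is compact for finite $K$. By \eqref{eq:tight} it is compact for $K=\infty$ too.

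Restrict the first $j+1$ eigenfunctions of $\wt\Omega_t$ to $\Omega_t^K$. Their Gram matrix tends to the identity as $K\to\infty$, and energies do not increase. The min-max principle gives $a_j\le\lambda_j(\wt\Omega_t)$.

Conversely, take the first $j+1$ orthonormal eigenfunctions of $\Omega_t^K$ and let $K\to\infty$. A diagonal subsequence converges weakly in $H^1$ and strongly in $L^2$ on every fixed $\Omega_t^{K_0}$. By \eqref{eq:tight}, the limits are orthonormal in $L^2(\wt\Omega_t)$. By lower semicontinuity they belong to $H^1(\wt\Omega_t)$, and the Rayleigh quotient is at most $a_j$ on their span. Hence $\lambda_j(\wt\Omega_t)\le a_j$, which proves (1).
\end{proof}

\begin{remark}
The sequence $(a_j)$ is produced by the construction, and we have no quantitative information on its density. The dependence on $t$ is proved to be continuous; we make no claim of differentiability.
\end{remark}

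\section{Examples}\label{sec:ex}

\subsection{Non-trivial deformations}

Let $\Omega\subset(-10,10)\times(-2,0)$ be a smooth simply connected domain which contains $(-10,10)\times\{-1\}$ and satisfies $\Omega\cap U=D$. Let $\psi$ be smooth and non-decreasing, with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$. Put $\Phi_t(x)=(x_1+t\psi(x_1),x_2)$ for $0\le t\le1$. The diameter of $\wt\Omega_t$ is attained between its two far ends, so it is strictly increasing in $t$. We obtain the following.

\begin{corollary}
There is a continuous family of pairwise non-congruent, bounded, simply connected planar domains with the same discrete Neumann spectrum. Their boundaries are rectifiable Jordan curves, smooth except at one point.
\end{corollary}

Products with a fixed cube give isospectral deformations in every dimension $d\ge3$.

The ends of a deformation can also be prescribed. Take two smooth bounded simply connected domains. Flatten each near one boundary point and move it rigidly, so that both agree with $D$ near the origin. There is a diffeomorphism $\Phi$ of the plane, equal to the identity near the origin, which maps the first onto the second. The maps $\Phi_t(x)=\Phi(tx)/t$, with $\Phi_0=\mathrm{id}$, define a path of domains. Thus \emph{any two such domains are joined by an isospectral path, after each has been altered in an arbitrarily small disc}.

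\subsection{Quantities which the spectrum does not determine}

The components of $T$ may carry unrelated domains. Taking constant paths, we see that any finite collection of smooth bounded connected domains becomes isospectral after each is altered in an arbitrarily small disc. The areas may be in any ratio, up to an arbitrarily small error, and the numbers of holes are arbitrary. For smooth domains both quantities are spectral invariants, so one singular boundary point is enough to make them inaudible.

The collection need not be finite. Let $\mathcal K$ be any $C^1$-compact set of embeddings $\Phi$ of the kind used in Section~\ref{sec:dom}. These embeddings form an open subset of an affine Banach space. Hence $\mathcal K$ is contained in finitely many compact convex sets of embeddings. Each of these is a continuous image of an interval, by the Hahn--Mazurkiewicz theorem. Theorem~\ref{thm:main} then gives \emph{a single sequence which is the Neumann spectrum of a modification, inside a prescribed small disc, of every domain $\Phi(\Omega)$ with $\Phi\in\mathcal K$}.

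\end{document}
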